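# Global ellipsoid and local self-balanced estimators for ARMA models with heavy tails, unit roots and nonstationary volatility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We obtain Gaussian inference for the coefficients of an ARMA model without assuming that the series or its noise is stationary. The noise has conditional median zero and may have an infinite mean. Its volatility follows no specified model: it may break, wander, explode or react to past shocks. The autoregressive polynomial may have any number of roots on or near the unit circle. A global self-weighted procedure first localizes the parameter. A local estimator then chooses the signs of its instruments by feedback, which cancels the effect of the other coefficients. Its $t$-ratio is asymptotically standard normal and its standard error is $O_p(n^{-1/2})$, uniformly over these models. For a stationary autoregression with a correct working volatility, the loss against the optimally weighted LAD estimator can be made arbitrarily small.

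*AMS subject classifications.* 62M10, 62F12, 62F25.

*Key words.* ARMA–GARCH model, asymptotic normality, heavy tails, nonstationary volatility, uniform inference, unit root.

## 1. Introduction

Let the observations follow the ARMA model

$$y_t=\mu+\sum_{i=1}^p\phi_iy_{t-i}+\sum_{i=1}^q\psi_i\varepsilon_{t-i}+\varepsilon_t,\tag{1.1}$$

$$\varepsilon_t=\sigma_t\eta_t,\tag{1.2}$$

where $\sigma_t>0$ is determined by the past and $\eta_t$ has conditional median zero. For stationary GARCH volatility, Francq and Zakoïan (2004) proved asymptotic normality of the Gaussian quasi-likelihood estimator when $E\varepsilon_t^4<\infty$. Self-weighting, introduced by Ling (2005), reduced this to a fractional moment of $\varepsilon_t$, with $E\eta_t^4<\infty$ in Ling (2007) and $E\eta_t^2<\infty$ in Zhu and Ling (2011). Zhu and Ling (2015) dropped the GARCH equation but kept stationarity. Xu and Phillips (2008) and Zhu (2019) allowed a deterministic variance function under moment conditions, and the latter paper left open the nonstationary case with infinite variance. She, Dai and Ling (2025) treated heavy-tailed autoregressions with time-varying GARCH-type noise.

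These results rely on a law of large numbers for the information matrix. That law can fail under nonstationary stochastic volatility [Hansen (1995), Boswijk et al. (2021)] and fails at unit roots [Chan and Wei (1988)], and the usual $t$-ratios are then not normal in general. Inference that is uniform in the autoregressive root is available under moment and stability conditions on the noise; see Mikusheva (2007), Andrews and Guggenberger (2014) and Montiel Olea and Plagborg-Møller (2021). Sign tests need no such conditions [Campbell and Dufour (1995), Coudin and Dufour (2009)], but they are exact only for hypotheses on the whole parameter vector. So and Shin (1999, 2001) obtained normal limits for an autoregressive root by using signs as instruments. For adaptively collected regression data with constant error variance, Deshpande et al. (2018) and Khamaru et al. (2021) removed the bias of least squares with recursively built weights.

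In this paper we construct an estimator $\hat\theta_n$ of any linear combination $\theta_0$ of the $\phi_i$ and $\psi_i$, and a standard error $\hat s_n$, such that

$$(\hat\theta_n-\theta_0)/\hat s_n\to_dN(0,1)\qquad\text{and}\qquad \hat s_n=O_p(n^{-1/2}).\tag{1.3}$$

One procedure gives (1.3) for stationary GARCH and IGARCH noise, explosive GARCH(1,1) noise and infinite-variance i.i.d. noise. It also does so for every predictable volatility of polynomial size whose successive ratios are bounded above and below. In each case the autoregressive roots may be stable, on the unit circle or local to it. To our knowledge, this is new even for the AR(2) model.

To see the idea, consider the statistic $\sum_tw_t\operatorname{sgn}\varepsilon_t$ with predictable weights $w_t=\pm1$. It is a simple random walk whatever the volatility does. The difficulty is that replacing $\varepsilon_t$ by a residual adds a bias from the other coefficients. This bias involves $1/\sigma_t$, which can be neither forecast nor averaged out. However, $1/\sigma_t$ enters as a positive factor, so the sign of $w_t$ that reduces the accumulated bias can be found without knowing $\sigma_t$. The resulting feedback rule is analyzed by the quadratic potential argument of Blackwell (1956). We also borrow the shallow-cut ellipsoid method [Grötschel, Lovász and Schrijver (1988)], the smoothed sign of Horowitz (1998) and the long autoregression of Berk (1974). The division into a global and a local step follows Ling (2007) and Zhu and Ling (2011).

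Section 2 constructs global confidence ellipsoids in a general regression. Section 3 defines the local estimator and proves its asymptotic normality. Section 4 establishes (1.3), gives examples and compares efficiencies. Three technical lemmas are proved in Section 5, and Section 6 concludes. The Appendix contains the proof of the global theorem.

## 2. Global confidence ellipsoids

We first study the regression

$$y_t=x_t'\pi^0+\delta_t+\varepsilon_t,\qquad t=1,\dots,n,\tag{2.1}$$

with $\varepsilon_t$ as in (1.2). The variables $y_t$ and $\eta_t$ are adapted to a filtration $\{\mathcal F_t\}$. The regressor $x_t\in\mathbb R^m\setminus\{0\}$, the approximation error $\delta_t$ and the volatility $\sigma_t$ are predictable, that is, $\mathcal F_{t-1}$-measurable. Only $x_t$ and $y_t$ are observed.

The whole model may depend on $n$, but the constants in the assumptions may not. Our conclusions are therefore uniform over any family of models on which the assumptions hold uniformly. We write "whp" for "with probability tending to one" and "most $t$" for "all but $o_p(n)$ of the times $t\le n$". Further, $C$ is a generic constant, $\mathbf e_i$ is the $i$th unit vector, $I(\cdot)$ is the indicator function and $\operatorname{sgn}0=1$.

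**Assumption 2.1.** Given $\mathcal F_{t-1}$, $\eta_t$ has a distribution function $G_t$ with $G_t(0)=1/2$ and a density $g_t$. For some constant $C_0$, $g_t\le C_0$ everywhere and $g_t\ge1/C_0$ on $[-1/C_0,1/C_0]$.

**Assumption 2.2.** $m\le C\log^2n$ and $|\pi^0|\le n/2$. Moreover, whp for all $t\le n$,
$$|x_t|\le\exp(\log^2n)\,\sigma_t\qquad\text{and}\qquad|\delta_t|\le n^{-3}\sigma_t .$$

Assumption 2.1 involves no moments, and $C_0$ need not be known. Assumption 2.2 is only a crude bound on size. It does not require the design to be stable or informative.

The sample is divided into consecutive stages $k=1,\dots,N$. Stage $k$ uses an ellipsoid
$$\mathcal E_k=\{\tilde\pi_k+M_ku:|u|\le1\},\qquad M_k\text{ positive definite},$$
and $\mathcal E_1$ is the ball of radius $n$ about the origin. For $t$ in stage $k$, written $t\in k$, put
$$e_t=y_t-x_t'\tilde\pi_k,\qquad z_t=M_k'x_t,\qquad d_t=|z_t|,\qquad\lambda_t=d_t/\sigma_t .$$
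Thus $d_t$ is the half-width of the range of fitted values at time $t$. The score of the LAD criterion with self-weights $1/d_s$ is
$$T_t(u)=\sum_{s\in k,\ s\le t}d_s^{-1}z_s\operatorname{sgn}(e_s-z_s'u).$$

Let $\mathcal P=\{\pm\mathbf e_i/(8m):i\le m\}$ and $R_n=\sqrt{mn}\log n$. Stage $k$ ends at the first $t$ for which $|T_t(\xi)|>16mR_n$ for some $\xi\in\mathcal P$. With $\nu=T_t(\xi)/|T_t(\xi)|$ for the first such $\xi$ in a fixed ordering, $\mathcal E_{k+1}$ is the ellipsoid of least volume containing
$$\{\tilde\pi_k+M_ku:\ |u|\le1,\ \nu'u\ge-1/(4m)\}.\tag{2.2}$$
The ellipsoid in use at time $t$ is predictable. The following theorem is proved in the Appendix.

**Theorem 2.1.** *Under Assumptions 2.1 and 2.2, whp:*

(i) *every $\mathcal E_k$ contains the ball of radius $n^{-3}\exp(-\log^2n)$ about $\pi^0$;*

(ii) *$N\le C\log^6n$;*

(iii) *$\sum_{t=1}^n\min(1,\lambda_t)\le\Lambda_n:=\sqrt n\log^{19}n$.*

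By part (iii), the conditional median is known at a typical time to within $n^{-1/2+o(1)}\sigma_t$, although the procedure never estimates $\sigma_t$.

Put $\varepsilon_t^*=\varepsilon_t+\delta_t$ and $u_k=M_k^{-1}(\pi^0-\tilde\pi_k)$. Since $\min_t|\eta_t|\ge n^{-2}$ whp, we have whp for all $k$ and $t\in k$
$$e_t=\varepsilon_t^*+z_t'u_k,\qquad|u_k|\le1,\qquad|\delta_t|\le|\varepsilon_t|/2 .\tag{2.3}$$

## 3. Local self-balanced estimator

The parameter of interest is $\theta_0=\Phi(\pi^0)$. Here $\Phi$ is a fixed $C^2$ function of the coordinates in a fixed finite set $\mathcal I$. It has bounded first and second derivatives, and $\nabla\Phi(\pi^0)\ne0$. For stage $k$, let $\tilde\theta_k=\Phi(\tilde\pi_k)$ and
$$\rho_k=\max_{i\in\mathcal I}|M_k'\mathbf e_i|,\qquad c_k=\begin{pmatrix}M_k'\nabla\Phi(\tilde\pi_k)\\ \rho_k^2\end{pmatrix},\qquad r_k=|c_k|,\qquad a_k=c_k/r_k .$$
The last coordinate of $c_k$ accounts for the curvature of $\Phi$. By Taylor's formula, every $u$ with $|u|\le1$ can be extended by one coordinate to a vector $\bar u$ such that
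$$\Phi(\tilde\pi_k+M_ku)-\tilde\theta_k=c_k'\bar u,\qquad|\bar u|\le C.\tag{3.1}$$
Correspondingly, put $\bar z_t=(z_t',0)'$ and $\bar z_t^\perp=\bar z_t-a_ka_k'\bar z_t$.

Let $\chi(x)=(3x-x^3)/2$ on $[-1,1]$ and $\chi(x)=\operatorname{sgn}x$ elsewhere, with derivative $\dot\chi$. Set
$$H=\exp(\sqrt{\log n}),\qquad\kappa=H^2/\sqrt n,\qquad h_t=Hd_t,$$
$$\chi_t=\chi(e_t/h_t),\qquad K_t=\dot\chi(e_t/h_t)/h_t\ge0 .$$
Note that $H=n^{o(1)}$, while $H$ grows faster than every power of $\log n$.

For $t\in k$, the weights are defined recursively by
$$b_t=\kappa\sum_{s\in k,\ s<t}w_sK_s\bar z_s^\perp,\qquad w_t=\omega_t\tau_t\operatorname{sgn}\{\bar z_t'(a_k-b_t)\}.\tag{3.2}$$
The switch $\omega_t\in\{0,1\}$ is specified below. The magnitudes $\tau_t$ may be any observable predictable variables that take values in a fixed interval $[1/B,B]$ and satisfy $\sum_t\tau_t^2=n+o_p(n)$. The choice $\tau_t\equiv1$ suffices until Theorem 4.2.

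Let $v_t$ be $r_k^{-1}M_k$ times the first $m$ coordinates of $a_k-b_t$. Then
$$\bar z_t'(a_k-b_t)=r_kx_t'v_t .$$

The image under $\Phi$ of $\bigcap_k\mathcal E_k$ is an interval. Denote its midpoint by $\tilde\theta_*$ and its length by $r_*$. By Theorem 2.1(i) and (3.1), whp $0<r_*\le Cr_k$ for all $k$. Put
$$A_k=\frac1{r_k}\sum_{t\in k}w_tK_t\bar z_t'a_k,\qquad A_*=\frac{\sqrt n}{Hr_*},\qquad A=A_*+\sum_{k=1}^NA_k .$$
The *self-balanced estimator* and its standard error are
$$\hat\theta_n=\frac1A\Big(\sum_{t=1}^nw_t\chi_t+A_*\tilde\theta_*+\sum_{k=1}^NA_k\tilde\theta_k\Big),\qquad\hat s_n=\frac{\sqrt n}{A}.\tag{3.3}$$
We show below that $A>0$ whp. Where (3.3) is undefined, any values may be used.

Let $J=\lceil\sqrt{\log n}\,\rceil$. Call $t>J$ a *collapse time* if $\min_{1\le j\le J}|\varepsilon_{t-j}|>n^{1/4}\sigma_t$. We use two more assumptions.

**Assumption 3.1.** $\sum_{t=2}^n|\log(\sigma_t/\sigma_{t-1})|=O_p(n)$.

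**Assumption 3.2.** One of the following holds.

(a) Each $G_t$ is symmetric about zero. In this case we take $\omega_t\equiv1$.

(b) Assumption 3.1 holds, there are $o_p(\sqrt n)$ collapse times, and $|G_t(x)+G_t(-x)-1|\le C_0|x|^{1+\gamma}$ for all $x$ and some $\gamma>0$. In this case we take $\omega_t=0$ for $t\le J$, and otherwise
$$\omega_t=I\Big(n^{1/3}\max_{0\le j\le J}d_{t-j}\le\min_{1\le j\le J}|e_{t-j}|\Big).$$

Case (a) places no further restriction on the volatility. Case (b) allows skewness, and its condition on $G_t$ holds when the densities are uniformly Hölder continuous at zero. At a collapse time, the volatility is smaller than each of the last $J$ shocks by a factor $n^{1/4}$. This never happens in a GARCH model when $n$ is large.

Two lemmas are needed. The first linearizes the statistic and is proved in Section 5. The second shows that the feedback works.

**Lemma 3.1.** *Under Assumptions 2.1, 2.2 and 3.2:*

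(i) *whp, $\sum_tK_td_t\le C\Lambda_n$ and $\#\{t:K_t\neq0\}\le CH\Lambda_n$;*

(ii) *$\sum_tw_t\chi_t=\sum_tw_t\operatorname{sgn}\eta_t+\sum_k\sum_{t\in k}w_tK_tz_t'u_k+o_p(\sqrt n)$;*

(iii) *$\omega_t=1$ for most $t$.*

**Lemma 3.2.** *Let $S_k=\sum_{t\in k}w_tK_t\bar z_t^\perp$. Under the same assumptions, whp*
$$\max_k|S_k|\le\frac{\sqrt n\log^{10}n}{H},\qquad\max_t|b_t|\le H\log^{10}n,\tag{3.4}$$
$$A\ge\frac{A_*}2+\sum_{t=1}^n\omega_t\tau_tK_t|x_t'v_t|.\tag{3.5}$$

*Proof.* Fix a stage, and let $S$ be a partial sum of the terms $w_tK_t\bar z_t^\perp$. Since $b_t\perp a_k$, adding the term at time $t$ increases $\kappa|S|^2/2$ by
$$w_tK_t\bar z_t'b_t+\tfrac\kappa2w_t^2K_t^2|\bar z_t^\perp|^2 .$$
The choice of sign in (3.2) gives $w_t\bar z_t'b_t=w_t\bar z_t'a_k-r_k|w_t||x_t'v_t|$. Summing over any initial part of the stage, we obtain the identity
$$\sum w_tK_t\bar z_t'a_k+\frac\kappa2\sum w_t^2K_t^2|\bar z_t^\perp|^2=r_k\sum|w_t|K_t|x_t'v_t|+\frac\kappa2|S|^2 .\tag{3.6}$$

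We have $K_td_t\le3/2$. By Lemma 3.1(i), whp the first term on the left is at most $C\Lambda_n$ and the second is at most $C\kappa\Lambda_n$. Both terms on the right are nonnegative. Hence $|S|^2\le C\Lambda_n/\kappa$, which gives (3.4).

Taking the whole stage in (3.6) gives
$$A_k\ge\sum_{t\in k}|w_t|K_t|x_t'v_t|-C\kappa\Lambda_n/r_k .$$
Finally, $\sum_k\kappa\Lambda_n/r_k\le CN\kappa\Lambda_n/r_*=n^{o(1)}/r_*$, which is negligible beside $A_*$. This proves (3.5). ∎

To describe the precision in a general design, define
$$\Delta_n=\sup\Big\{|\Phi(\pi)-\theta_0|:\ \sum_{t=1}^n\min\big(1,|x_t'(\pi-\pi^0)|/\sigma_t\big)\le2\Lambda_n\Big\}.$$

**Theorem 3.1.** *Under Assumptions 2.1, 2.2 and 3.2:*

(i) *$(\hat\theta_n-\theta_0)/\hat s_n=n^{-1/2}\sum_{t=1}^nw_t\operatorname{sgn}\eta_t+o_p(1)\to_dN(0,1)$;*

(ii) *$\hat s_n\le4H\Delta_n$ whp.*

*Proof.* (i) Let $\bar u_k$ extend $u_k$ as in (3.1). Then
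$$\sum_{t\in k}w_tK_tz_t'u_k=(A_kc_k+S_k)'\bar u_k=A_k(\theta_0-\tilde\theta_k)+S_k'\bar u_k .$$
Substituting this and Lemma 3.1(ii) in (3.3), we get
$$A(\hat\theta_n-\theta_0)=\sum_tw_t\operatorname{sgn}\eta_t+\sum_kS_k'\bar u_k+A_*(\tilde\theta_*-\theta_0)+o_p(\sqrt n).$$
Whp the second term is at most $C\sqrt n\log^{16}n/H$ in absolute value, by (3.4) and Theorem 2.1(ii). The third is at most $\sqrt n/H$. Both are $o(\sqrt n)$.

The first term is a martingale with bounded increments. By Lemma 3.1(iii), its conditional variances sum to $\sum_t\omega_t\tau_t^2=n+o_p(n)$. The martingale central limit theorem now gives (i).

(ii) If $\pi\in\bigcap_k\mathcal E_k$, then whp $|x_t'(\pi-\pi^0)|\le2d_t$ for all $t$. Theorem 2.1(iii) therefore gives $r_*\le2\Delta_n$. By (3.5), $\hat s_n\le2Hr_*$. ∎

**Remark 3.1.** Part (ii) yields faster rates when the design is very informative. Let $y_t$ be a random walk whose i.i.d. increments have mean zero and finite variance and satisfy our assumptions, and take $x_t=(1,y_{t-1})'$. By Donsker's theorem, whp no interval of length $\sqrt n/\log n$ contains half of the observations. For the autoregressive coefficient this gives $\Delta_n\le n^{-1+o(1)}$, and so $\hat s_n\le n^{-1+o(1)}$ whp.

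**Remark 3.2.** A normal pivot could also be produced by adding artificial noise to $\tilde\theta_*$, at the cost of a diverging factor in the length of the interval. The sum in (3.5) is what removes this factor. In the next section it gives the exact rate $n^{-1/2}$ and, for autoregressions, nearly the optimal constant.

## 4. ARMA models, examples and efficiency

We return to (1.1). Write $\phi(z)=1-\sum\phi_iz^i$, $\psi(z)=1+\sum\psi_iz^i$ and $\ell=p+q$. Let $D=\lceil\log^2n\rceil$ if $q\geq1$, and $D=p$ if $q=0$. The first $D$ observations serve only as initial values, so we index the sample as $y_{1-D},\dots,y_n$. Put
$$x_t=(1,y_{t-1},\dots,y_{t-D})',\qquad Y_t=1+\max_{1\le j\le D}|y_{t-j}|+\max_{1\le j\le D+q}|\varepsilon_{t-j}| .$$

**Assumption 4.1.** The coefficients of (1.1) lie in a known compact set $\Theta$. At each point of $\Theta$, $\psi(z)\ne0$ for $|z|\le1$, the polynomials $\phi$ and $\psi$ are coprime, and either $\phi$ has degree $p$ or $\psi$ has degree $q$.

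**Assumption 4.2.** The laws of the $\eta_t$ are uniformly tight, and $\max_{t\le n}\log^+(Y_t/\sigma_t)=o_p(\log^2n)$.

Assumption 4.1 says nothing about the location of the roots of $\phi$. They are restricted only through Assumption 4.2.

We first put (1.1) in the form (2.1). Let $\varpi(z)$ be the Taylor polynomial of $1/\psi(z)$ of degree $D-p$. Then $\varpi\psi-1$ contains only the powers $D-p+1,\dots,D-p+q$, with coefficients $O(\rho^D)$ for some $\rho<1$. Applying the lag filter $\varpi$ to (1.1) gives (2.1), where
$$\pi_0^0=\varpi(1)\mu,\qquad 1-\sum_{j=1}^D\pi^0_jz^j=\varpi(z)\phi(z),\qquad|\delta_t|\le C\rho^DY_t .$$
When $q=0$ we have $\delta_t=0$. The vector $\pi^0$ is bounded, so Assumption 2.2 follows from Assumptions 4.1 and 4.2.

Next we express $\theta_0$ as a function of $\pi^0$. For large $n$,
$$\psi(z)\Big(1-\sum_{j\le\ell}\pi^0_jz^j\Big)\equiv\phi(z)\pmod{z^{\ell+1}} .$$
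These are $\ell$ linear equations for the $\phi_i$ and $\psi_i$. A solution of the homogeneous system is a pair of polynomials $P,Q$ of degrees at most $p,q$ that vanish at zero and satisfy $Q\phi\equiv P\psi\pmod{z^{\ell+1}}$. Comparing degrees gives $Q\phi=P\psi$, and Assumption 4.1 then forces $P=Q=0$. The system is therefore nonsingular.

It follows that any nonzero linear combination $\theta_0$ of the $\phi_i$ and $\psi_i$ is a smooth function of $\pi^0_1,\dots,\pi^0_\ell$, with nonzero gradient, near the image of $\Theta$. Multiplying by a smooth cutoff gives a function $\Phi$ as in Section 3, with $\mathcal I=\{1,\dots,\ell\}$. If $q=0$, we simply take the linear function $\Phi(\pi)=c'\pi$.

The next two lemmas are proved in Section 5. Both suppose Assumptions 2.1, 3.1, 3.2, 4.1 and 4.2. Write $|v|_\ell=\max_{1\le i\le\ell}|v_i|$.

**Lemma 4.1.** *Let $V_t\in\mathbb R^m$ be predictable, with $V_t=V_{t-1}$ for most $t$. For every sequence $\upsilon_n\downarrow0$, most $t$ satisfy $|x_t'V_t|\ge\upsilon_n\sigma_t|V_t|_\ell$.*

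The lemma applies to $v_t$. Indeed, $v_t$ changes only after the end of a stage or after a time with $K_t\ne0$, and whp there are at most $n^{1/2+o(1)}$ such times.

Let $\mathcal T$ be the predictable set of times $t$ at which $\omega_t=1$, $\pi^0\in\mathcal E_k$, $|\delta_t|\le n^{-3}\sigma_t$,
$$n^{-2/3}\le\lambda_t\le n^{-2/5}\qquad\text{and}\qquad|\nabla\Phi(\tilde\pi_k)'v_t-1|\le1/\log n ,$$
where $k$ is the stage of $t$.

**Lemma 4.2.** (i) *$(n-\#\mathcal T)\,I(r_*>n^{-3/5})=o_p(n)$.*

(ii) *For any uniformly bounded predictable $\zeta_t$,*
$$\sum_{t\in\mathcal T}\zeta_t\sigma_tK_t=2\sum_{t\in\mathcal T}\zeta_t\bar g_t+o_p(n),$$
*where $\bar g_t$ is a weighted average of $g_t$ over $[-n^{-1/3},n^{-1/3}]$.*

We now come to the main result.

**Theorem 4.1.** *Under Assumptions 2.1, 3.1, 3.2, 4.1 and 4.2,*
$$\frac{\hat\theta_n-\theta_0}{\hat s_n}\to_dN(0,1)\qquad\text{and}\qquad\hat s_n=O_p(n^{-1/2}).$$
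*Hence $\hat\theta_n\pm z_{\alpha/2}\hat s_n$, where $z_{\alpha/2}$ is the upper $\alpha/2$ normal quantile, has limiting coverage $1-\alpha$ and length $O_p(n^{-1/2})$.*

*Proof.* Normality follows from Theorem 3.1. For the rate it suffices to show that, for every $\upsilon_n\downarrow0$, we have $A\ge\upsilon_nn/C$ whp.

If $r_*\le n^{-3/5}$, then (3.5) gives $A\ge n^{11/10}/(2H)\ge n$.

Otherwise most $t$ belong to $\mathcal T$, by Lemma 4.2(i). On $\mathcal T$ we have $|v_t|_\ell\ge1/C$, because $\nabla\Phi$ is bounded. By Lemma 4.1, most $t$ then satisfy $|x_t'v_t|\ge\upsilon_n\sigma_t/C$. Let $\zeta_t$ be the indicator of this inequality. By (3.5), Lemma 4.2(ii) and $\bar g_t\ge1/C_0$, whp
$$A\ge\frac{\upsilon_n}{C}\sum_{t\in\mathcal T}\zeta_t\sigma_tK_t\ge\frac{\upsilon_nn}{C}.\qquad∎$$

We next check the assumptions in three examples. In each, the process starts from fixed initial values of $y_t$, and $\Theta$ satisfies Assumption 4.1. The $\eta_t$ are i.i.d. and independent of the past, with median zero and $E|\eta_t|^\iota<\infty$ for some $\iota>0$. Their density is bounded, and it is positive and Hölder continuous at zero.

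The polynomial $\phi$ may be any polynomial with no zero in $|z|<1-a/n$, where $a$ is a constant. The coefficients of $1/\phi$ up to order $2n$ are then $O(n^p)$. Assumption 4.2 therefore holds if, for some $a'$,
$$\max_{s\le t\le n}(1+\sigma_s)/\sigma_t=O_p(n^{a'}).\tag{4.1}$$

**Example 4.1** (Stationary GARCH and IGARCH). Let $\varepsilon_t$ be a strictly stationary solution of
$$\sigma_t^2=\alpha_0+\sum_i\alpha_i\varepsilon_{t-i}^2+\sum_j\beta_j\sigma_{t-j}^2,$$
with $\alpha_0>0$ and $\alpha_i>0$ for some $i\geq 1$. Then $\sigma_t^2\ge\alpha_0$, and $\sigma_t$ has a finite moment of some positive order [Berkes, Horváth and Kokoszka (2003)]. This gives (4.1) and Assumption 3.1. Since $\sigma_t^2\ge\alpha_i\varepsilon_{t-i}^2$, there are no collapse times for large $n$. This class contains the noise processes of Zhu and Ling (2011) whose innovation density is Hölder continuous at zero.

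**Example 4.2** (Explosive GARCH(1,1)). Let $\sigma_{t+1}^2=\alpha_0+\varsigma_t\sigma_t^2$, where $\varsigma_t=\alpha_1\eta_t^2+\beta_1$, $\alpha_0,\alpha_1>0$ and $E\log\varsigma_t>0$. Assumption 3.1 follows from
$$\log\varsigma_t\le\log(\sigma_{t+1}^2/\sigma_t^2)\le\log(1+\varsigma_t).$$
We have $E\varsigma_t^{-\iota'}\le1$ for small $\iota'>0$, and $\sigma_s^2/\sigma_t^2\le\prod_{s\le i<t}\varsigma_i^{-1}$. Markov's inequality and a union bound give (4.1). As before, there are no collapse times.

**Example 4.3** (No volatility model). Let $\sigma_t$ be any predictable sequence with
$$n^{-a}\le\sigma_t\le n^a\qquad\text{and}\qquad1/a\le\sigma_t/\sigma_{t-1}\le a .$$
Then (4.1) and Assumption 3.1 are immediate. For large $n$, a collapse at $t$ requires $|\eta_{t-j}|>n^{1/5}$ for all $j\le J$, which has probability $o(1/n)$. This example includes i.i.d. Cauchy noise, deterministic variance breaks, and breaks triggered by the observed series.

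In all three examples, $\sigma_t$ may be multiplied by any predictable factor that is bounded away from zero and infinity.

We end the section with a comparison of efficiency for $q=0$. Let $X_t=x_t/\sigma_t$. Suppose that $\{X_t\}$ is stationary and ergodic, that $\Sigma=EX_tX_t'$ is finite and positive definite, and that $g_t=g$ is continuous at zero. The classical benchmark is the infeasible LAD estimator with weights $1/\sigma_t$. Its asymptotic variance for $c'\pi$ is $c'\Sigma^{-1}c/\{4g^2(0)\}$, the smallest among weighted LAD estimators.

Let $\hat\sigma_t>0$ be any observable predictable working volatility, and put $\hat X_t=x_t/\hat\sigma_t$. Divide time into blocks of length $n_1=\lfloor n^{1/4}\rfloor$. Let $\hat\Sigma_t$ be the average of $\hat X_s\hat X_s'$ over the block preceding that of $t$, and put
$$\hat\zeta_t=|\hat X_t'v_t|/(v_t'\hat\Sigma_tv_t)^{1/2},$$
with value 1 when this is undefined. Let $\tau_t^\circ$ be $\hat\zeta_t$ clipped to $[1/B,B]$. Choose $\tau_t$ as the point of $[1/B,B]$ nearest to $\tau_t^\circ$ for which the block can still be completed with $\sum\tau_s^2=n_1$. In a final incomplete block, take $\tau_t=1$.

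These magnitudes are admissible in (3.2). Theorem 4.1 therefore holds whether or not the working volatility is correct.

**Theorem 4.2.** *Suppose that the assumptions of Theorem 4.1 and the stationarity conditions above hold, and that $n^{-1}\sum_t|\hat X_t-X_t|^2\to_p0$. For every $\upsilon>0$ and all large $B$, whp*
$$\sqrt n\,\hat s_n\le(1+\upsilon)\frac{(c'\Sigma^{-1}c)^{1/2}}{2g(0)} .$$

*Proof.* If $r_*\le n^{-3/5}$, then $\hat s_n\le2Hn^{-3/5}$ whp and the claim holds. We therefore work on the event $r_*>n^{-3/5}$.

Write $\|\cdot\|$ for the root mean square over a block. Let $C_1$ be the operator norm of $\Sigma^{-1/2}$, and put $U_t=C_1|X_t|I(C_1|X_t|>B)$. By the $L^1$ ergodic theorem and Markov's inequality, whp all but a fraction $o(1)$ of the blocks have these properties:

- the averages of $X_tX_t'$ and $\hat X_t\hat X_t'$ over the block and over its predecessor are $\Sigma+o(1)$;
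- $\|\,|\hat X-X|\,\|=o(1)$ and $\|U\|^2=EU_t^2+o(1)$.

There are about $n^{3/4}$ blocks, and $v_t$ changes at most $n^{1/2+o(1)}$ times. Using Lemma 4.2(i), we may also require $v_t$ to be constant and nonzero on the block.

Put $\zeta_t=|X_t'v_t|/(v_t'\Sigma v_t)^{1/2}$, so that $\zeta_t\le C_1|X_t|$. On such a block, $\|\zeta\|=1+o(1)$ and $\|\hat\zeta-\zeta\|=o(1)$. Hence
$$\|\tau^\circ-\zeta\|\le B^{-1}+(EU_t^2)^{1/2}+o(1).$$
Once $\tau_t$ has been adjusted downward, all later values in the block equal $1/B$. Once it has been adjusted upward, they all equal $B$. Thus $\tau_t-\tau_t^\circ$ keeps one sign on the block, and
$$\|\tau-\tau^\circ\|^2\le\big|1-\|\tau^\circ\|^2\big| .$$
Therefore $\|\tau-\zeta\|\le\upsilon_B+o(1)$, where $\upsilon_B\to0$ as $B\to\infty$. Since $\|\tau\|=1$, the block average of $\tau_t\min(\tau_t,\zeta_t)$ is at least $1-\upsilon_B-o(1)$.

On $\mathcal T$ we have $c'v_t\ge1-1/\log n$. The Cauchy–Schwarz inequality then gives
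$$|x_t'v_t|\ge\{1-o(1)\}\,\sigma_t\zeta_t\,(c'\Sigma^{-1}c)^{-1/2}.$$
Apply (3.5), and then Lemma 4.2 with the bounded variables $\tau_t\min(\tau_t,\zeta_t)$. This yields
$$A/n\ge2g(0)(1-\upsilon_B)(c'\Sigma^{-1}c)^{-1/2}-o_p(1).\qquad∎$$

For i.i.d. noise with finite variance and stable roots, we may take $\hat\sigma_t$ constant. The benchmark is then the ordinary LAD estimator.

## 5. Proofs of Lemmas 3.1, 4.1 and 4.2

We write $E_{t-1}$ for expectation given $\mathcal F_{t-1}$ and use two standard facts.

- *Azuma's inequality.* A martingale with $n$ increments bounded by one stays within $\frac12\sqrt n\log n$ of zero, except with probability at most $2\exp(-\log^2n/8)$.
- *Lenglart's inequality.* A martingale is $o_p(a_n)$ if its conditional variances sum to $o_p(a_n^2)$. A sum of nonnegative terms is $o_p(1)$ if their conditional means sum to $o_p(1)$.

**Proof of Lemma 3.1.** (i) Let $I_t=I(|\varepsilon_t^*|\le2h_t)$. By Assumption 2.1, $E_{t-1}I_t\le CH\min(1,\lambda_t)$. Theorem 2.1(iii) and Azuma's inequality give $\sum_tI_t\le CH\Lambda_n$ whp.

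By (2.3), $|e_t-\varepsilon^*_t|\le d_t\le h_t$. So if $I_t=0$, then $K_t=0$ and $\chi_t=\chi(\varepsilon_t^*/h_t)$. In particular $K_td_t\le3I_t/(2H)$, and (i) follows.

(ii) We replace $\chi_t$ by $\operatorname{sgn}\eta_t$ in three steps. First, $\dot\chi$ is Lipschitz with constant 3, so whp for all $t$
$$|\chi_t-\chi(\varepsilon_t^*/h_t)-K_tz_t'u_k|\le\tfrac32H^{-2}I_t .$$
The sum of these errors is at most $C\Lambda_n/H=o(\sqrt n)$.

Second, $\chi$ is monotone with total variation 2, so
$$E_{t-1}|\chi(\varepsilon_t^*/h_t)-\chi(\varepsilon_t/h_t)|\le2C_0|\delta_t|/\sigma_t .$$
By Assumption 2.2, replacing $\varepsilon_t^*$ by $\varepsilon_t$ changes the sum by $o_p(1)$.

Third, let $W_t=\chi(\varepsilon_t/h_t)-\operatorname{sgn}\eta_t$. Then $|W_t|\le I(|\varepsilon_t|\le h_t)$, so $\sum_tE_{t-1}W_t^2\le CH\Lambda_n=o(n)$ whp. Hence $\sum_tw_t(W_t-E_{t-1}W_t)=o_p(\sqrt n)$.

It remains to bound the conditional means. From $\chi(a)=\frac12\int\dot\chi(x)\operatorname{sgn}(a-x)\,dx$ we get
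$$E_{t-1}W_t=-\int_0^1\dot\chi(x)\{G_t(H\lambda_tx)+G_t(-H\lambda_tx)-1\}\,dx .$$
This vanishes in case (a). In case (b) its absolute value is at most $\min\{1,C_0(H\lambda_t)^{1+\gamma}\}$.

If $\omega_t=1$ in case (b), then (2.3) gives $|e_{t-j}|\le3|\varepsilon_{t-j}|$ for $1\le j\le J$. Hence $\lambda_t\le3n^{-1/12}$ unless $t$ is a collapse time. Therefore
$$\sum_t\omega_t|E_{t-1}W_t|\le o_p(\sqrt n)+CH^{1+\gamma}n^{-\gamma/12}\Lambda_n=o_p(\sqrt n),$$
which proves (ii).

(iii) Only case (b) needs proof. Most $t$ satisfy, for all $0\le j\le J$,
$$\lambda_{t-j}\le n^{-2/5},\qquad|\eta_{t-j}|\ge n^{-1/20},\qquad|\log(\sigma_{t-j}/\sigma_t)|\le\log^{3/4}n .$$
Indeed, the numbers of exceptional $t$ are $O_p(Jn^{2/5}\Lambda_n)$, $O_p(Jn^{19/20})$ and $O_p(Jn/\log^{3/4}n)$. These bounds follow from Theorem 2.1(iii), Assumption 2.1 and Assumption 3.1, respectively.

For the remaining $t$, (2.3) gives
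$$|e_{t-j}|\ge|\varepsilon_{t-j}|/2-d_{t-j}\ge n^{-1/20-o(1)}\sigma_t,\qquad n^{1/3}d_{t-j}\le n^{-1/15+o(1)}\sigma_t .$$
Thus $\omega_t=1$ for large $n$. ∎

**Proof of Lemma 4.1.** For most $t$ we have $V_t=V_{t-\ell}$. So fix $t>\ell$ and consider $V=V_{t-\ell}$, which is $\mathcal F_{t-\ell-1}$-measurable. We may assume $|V|_\ell=1$, since the claim is homogeneous and is trivial when $|V|_\ell=0$. By (1.1),
$$x_t'V=\sum_{j=1}^\ell f_j\varepsilon_{t-j}+f_0,$$
where $f_0,\dots,f_\ell$ are $\mathcal F_{t-\ell-1}$-measurable. The map from the coordinates $1,\dots,\ell$ of $V$ to $(f_1,\dots,f_\ell)$ is triangular with unit diagonal, and its entries are bounded on $\Theta$. Hence $\max_{j\geq1}|f_j|\ge c_0$ for a constant $c_0>0$.

Fix $\vartheta\in(0,1)$, and let $j\geq1$ be the least index with $|f_j|\ge c_0\vartheta^{\ell-j}$. This index is $\mathcal F_{t-\ell-1}$-measurable, and $|f_i|\le\vartheta|f_j|$ for $1\le i<j$.

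Let $\mathcal B_t$ be the event that $|\eta_{t-1}|,\dots,|\eta_{t-\ell}|$ and all ratios among $\sigma_t,\dots,\sigma_{t-\ell}$ are at most $R$. On $\mathcal B_t$, the inequality $|x_t'V|<\upsilon_n\sigma_t$ implies
$$\Big|\eta_{t-j}+\frac{f_0+\sum_{i>j}f_i\varepsilon_{t-i}}{f_j\sigma_{t-j}}\Big|\le\ell\vartheta R^2+\frac{\upsilon_nR}{c_0\vartheta^\ell}.$$
The fraction on the left is $\mathcal F_{t-j-1}$-measurable. By Assumption 2.1, this event has probability at most $2C_0\ell\vartheta R^2+o(1)$, uniformly in $t$.

As $\vartheta$ is arbitrary, for each $R$ there are $o_p(n)$ times at which $\mathcal B_t$ occurs and the inequality of the lemma fails for $V$. By tightness and Assumption 3.1, the proportion of times at which $\mathcal B_t$ fails is arbitrarily small in probability when $R$ is large. ∎

**Proof of Lemma 4.2.** (i) Work on the event $r_*>n^{-3/5}$. Then whp $r_k\ge n^{-3/5}/C$ for all $k$. By Theorem 2.1, Assumption 2.2 and Lemma 3.1(iii), most $t$ satisfy the first three conditions defining $\mathcal T$, together with $\lambda_t\le n^{-2/5}$.

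For $t\in k$, let $V_t=M_kM_k'\mathbf e_i/\rho_k$, where $i$ attains the maximum in the definition of $\rho_k$. Then $|V_t|_\ell\ge\rho_k$ and $|x_t'V_t|\le d_t$, and $V_t$ is constant on each stage. Lemma 4.1 with $\upsilon_n=1/\log n$ gives
$$\rho_k\le\lambda_t\log n\le n^{-2/5}\log n\qquad\text{for most }t .$$
Since $c_k'(a_k-b_t)=r_k$, it follows from (3.4) that, for most $t$,
$$|\nabla\Phi(\tilde\pi_k)'v_t-1|\le\rho_k^2(1+|b_t|)/r_k\le n^{-1/5+o(1)} .$$
In particular $|v_t|_\ell\ge1/C$. Applying Lemma 4.1 to $v_t$, we find that most $t$ satisfy
$$\frac{\sigma_t}{C\log n}\le|x_t'v_t|\le\frac{d_t(1+|b_t|)}{r_k}\le n^{3/5+o(1)}d_t .$$
Hence $\lambda_t\ge n^{-2/3}$, and $t\in\mathcal T$.

(ii) For $t\in\mathcal T$,
$$E_{t-1}(\sigma_tK_t)=\int\dot\chi(x)\,g_t\Big(\frac{h_tx-\delta_t-z_t'u_k}{\sigma_t}\Big)dx=2\bar g_t ,$$
because $\int\dot\chi=2$ and the argument of $g_t$ is at most $(H+1)n^{-2/5}+n^{-3}$ in absolute value. Also $0\le\sigma_tK_t\le\frac32n^{2/3}$, so the conditional variance of $\sigma_tK_t$ is at most $Cn^{2/3}$. The centered sum is therefore $O_p(n^{5/6})$. ∎

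## 6. Concluding remarks

Root-$n$ Gaussian inference for ARMA coefficients does not require stationarity of the series, a model for the volatility, or a finite mean of the noise. For stationary autoregressions with a correct working volatility, this protection has an arbitrarily small first-order cost. Theorem 3.1 makes no use of the ARMA structure, so it also applies to predictive regressions and to adaptively collected data.

The results have several limits. Fixed explosive autoregressive roots are excluded by Assumption 4.2. The parameters of the volatility are not estimated. Efficiency is established only for $q=0$, relative to weighted LAD. Finally, the thresholds were chosen to keep the proofs short and are far too conservative for ordinary sample sizes, so we make no claim about finite-sample performance.

## Appendix

**Proof of Theorem 2.1.** Apply Azuma's inequality to each coordinate of the martingale $\sum_{s\le t}d_s^{-1}z_s\operatorname{sgn}\eta_s$. Whp its increment over every time interval has norm at most $R_n$. Whp also $\min_t|\eta_t|\ge n^{-2}$ and the bounds of Assumption 2.2 hold. We work on the intersection of these events.

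Let $\mathcal B$ be the ball in (i). For $\pi\in\mathcal B$ and large $n$,
$$|\delta_t+x_t'(\pi^0-\pi)|\le2n^{-3}\sigma_t\le|\varepsilon_t|/2 .$$
Hence $\operatorname{sgn}(y_t-x_t'\pi)=\operatorname{sgn}\eta_t$ for all $t$.

(i) Clearly $\mathcal B\subset\mathcal E_1$. Suppose $\mathcal B\subset\mathcal E_k$, and write $\pi\in\mathcal B$ as $\tilde\pi_k+M_ku$. Then $|T_t(u)|\le R_n$ throughout stage $k$. For $\xi\in\mathcal P$, monotonicity of the sign gives
$$\{T_t(\xi)-T_t(u)\}'(u-\xi)=2\sum_{s\in k,\ s\le t}\frac{|z_s'(u-\xi)|}{d_s}\,I\{\operatorname{sgn}(e_s-z_s'\xi)\ne\operatorname{sgn}\eta_s\}\ge0 .\tag{A.1}$$
Thus $T_t(\xi)'(u-\xi)\ge-2R_n$. When the stage ends through $\xi$, we obtain
$$\nu'u\ge-|\xi|-\frac{2R_n}{16mR_n}=-\frac1{4m}.$$
So $\pi$ lies in the set (2.2), and $\mathcal B\subset\mathcal E_{k+1}$.

(ii) Put $s=1/(2m)$. Every $u$ in (2.2) satisfies
$$|u|^2+s(\nu'u+s/2)(\nu'u-1)\le1 .$$
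Completing the square shows that this is an ellipsoid whose volume, relative to the unit ball, is at most
$$(1+3s^2/4)^{m/2}(1+s)^{-1/2}\le\exp\{-3/(32m)\}.$$
The volume of $\mathcal E_k$ thus decreases by this factor at each stage, and it never falls below that of $\mathcal B$. Hence $N\le Cm^2\log^2n\le C\log^6n$.

(iii) Let $\beta=1/(8m^{3/2})$. Some coordinate of $z_t$ is at least $d_t/\sqrt m$ in absolute value. We can therefore choose a predictable $\xi_t\in\mathcal P$ with $|z_t'(u_k-\xi_t)|\ge\beta d_t$. Define
$$\mathcal H_t=\{\varepsilon_t\,z_t'(u_k-\xi_t)<0,\ |\varepsilon_t|<\beta d_t/2\}.$$
By Assumption 2.1,
$$P(\mathcal H_t\mid\mathcal F_{t-1})\ge\beta\min(1,\lambda_t)/C .\tag{A.2}$$

On $\mathcal H_t$ we have $|\varepsilon_t^*|<\beta d_t$. Hence $e_t-z_t'\xi_t=\varepsilon_t^*+z_t'(u_k-\xi_t)$ has the sign opposite to that of $\eta_t$. Such a time contributes at least $2\beta$ to the sum in (A.1), taken with $u=u_k$ and $\xi=\xi_t$.

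At the last time of a stage, $|T_t(\xi)|\le16mR_n+1$ for all $\xi\in\mathcal P$, so the left side of (A.1) is at most $36mR_n$. Summing over the $2m$ points of $\mathcal P$ and over the stages gives
$$\sum_{t=1}^nI(\mathcal H_t)\le36Nm^2R_n/\beta .$$
By Azuma's inequality and (A.2), whp
$$\sum_{t=1}^n\min(1,\lambda_t)\le\frac C\beta\Big(\frac{Nm^2R_n}{\beta}+\sqrt n\log n\Big)\le C\sqrt n\log^{18}n\le\Lambda_n .\qquad∎$$

## References

Andrews, D. W. K. and Guggenberger, P. (2014). A conditional-heteroskedasticity-robust confidence interval for the autoregressive parameter. *Rev. Econ. Stat.* **96** 376–381.

Berk, K. N. (1974). Consistent autoregressive spectral estimates. *Ann. Statist.* **2** 489–502.

Berkes, I., Horváth, L. and Kokoszka, P. (2003). GARCH processes: Structure and estimation. *Bernoulli* **9** 201–227.

Blackwell, D. (1956). An analog of the minimax theorem for vector payoffs. *Pacific J. Math.* **6** 1–8.

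Boswijk, H. P., Cavaliere, G., Georgiev, I. and Rahbek, A. (2021). Bootstrapping non-stationary stochastic volatility. *J. Econometrics* **224** 161–180.

Campbell, B. and Dufour, J.-M. (1995). Exact nonparametric orthogonality and random walk tests. *Rev. Econ. Stat.* **77** 1–16.

Chan, N. H. and Wei, C. Z. (1988). Limiting distributions of least squares estimates of unstable autoregressive processes. *Ann. Statist.* **16** 367–401.

Coudin, E. and Dufour, J.-M. (2009). Finite-sample distribution-free inference in linear median regressions under heteroscedasticity and non-linear dependence of unknown form. *Econom. J.* **12** S19–S49.

Deshpande, Y., Mackey, L., Syrgkanis, V. and Taddy, M. (2018). Accurate inference for adaptive linear models. In *Proc. 35th International Conference on Machine Learning*.

Francq, C. and Zakoïan, J.-M. (2004). Maximum likelihood estimation of pure GARCH and ARMA–GARCH processes. *Bernoulli* **10** 605–637.

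Grötschel, M., Lovász, L. and Schrijver, A. (1988). *Geometric Algorithms and Combinatorial Optimization*. Springer, Berlin.

Hansen, B. E. (1995). Regression with nonstationary volatility. *Econometrica* **63** 1113–1132.

Horowitz, J. L. (1998). Bootstrap methods for median regression models. *Econometrica* **66** 1327–1351.

Khamaru, K., Deshpande, Y., Lattimore, T., Mackey, L. and Wainwright, M. J. (2021). Near-optimal inference in adaptive linear regression. arXiv:2107.02266.

Ling, S. (2005). Self-weighted least absolute deviation estimation for infinite variance autoregressive models. *J. R. Stat. Soc. Ser. B* **67** 381–393.

Ling, S. (2007). Self-weighted and local quasi-maximum likelihood estimators for ARMA–GARCH/IGARCH models. *J. Econometrics* **140** 849–873.

Mikusheva, A. (2007). Uniform inference in autoregressive models. *Econometrica* **75** 1411–1452.

Montiel Olea, J. L. and Plagborg-Møller, M. (2021). Local projection inference is simpler and more robust than you think. *Econometrica* **89** 1789–1823.

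She, R., Dai, L. and Ling, S. (2025). A two-step estimating approach for heavy-tailed AR models with non-zero median GARCH-type noises. arXiv:2506.11509.

So, B. S. and Shin, D. W. (1999). Cauchy estimators for autoregressive processes with applications to unit root tests and confidence intervals. *Econometric Theory* **15** 165–176.

So, B. S. and Shin, D. W. (2001). An invariant sign test for random walks based on recursive median adjustment. *J. Econometrics* **102** 197–229.

Xu, K.-L. and Phillips, P. C. B. (2008). Adaptive estimation of autoregressive models with time-varying variances. *J. Econometrics* **142** 265–280.

Zhu, K. (2019). Statistical inference for autoregressive models under heteroscedasticity of unknown form. *Ann. Statist.* **47** 3185–3215.

Zhu, K. and Ling, S. (2011). Global self-weighted and local quasi-maximum exponential likelihood estimators for ARMA–GARCH/IGARCH models. *Ann. Statist.* **39** 2131–2163.

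Zhu, K. and Ling, S. (2015). LADE-based inference for ARMA models with unspecified and heavy-tailed heteroscedastic noises. *J. Amer. Statist. Assoc.* **110** 784–794.
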